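# Exponential Quantum Advantage in Number-on-Forehead Communication Beyond Three Players

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k\ge3$ and $\varepsilon>0$, we construct an explicit partial Boolean function that $k$ players in the Number-on-Forehead (NOF) model can compute with $O(\log n)$ qubits, while every interactive randomized protocol needs $\Omega(n^{1/(2k-2)-\varepsilon})$ bits. Such a separation was known only for three players, with a lower bound of $\widetilde\Omega(n^{1/32})$ (Wang, Wu, and Yang, 2026). For three players our exponent is $1/4-\varepsilon$. The separation remains superpolynomial for $k=o(\log n/\log\log n)$. Our quantum protocol uses logarithmically many clean qubits, whereas theirs needs only one per run.

The proof uses no regularity decomposition. It rests on the fact that the $t$-th power of the box norm of side $t$ is subadditive along the tree of a classical NOF protocol. This yields a lifting theorem from two-party rectangle bounds to any number of players.

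## 1 Introduction

Does quantum communication keep its exponential advantage when many players each see almost the whole input? In the NOF model of Chandra, Furst, and Lipton [CFL83], the input has $k$ parts and player $i$ sees all of them except the $i$-th. For $k=2$, exponential separations go back to Raz [Raz99]. For larger $k$ the main tool for randomized lower bounds is discrepancy, which applies to quantum protocols as well [LSS09].

**Quantum advantage with three players.** Wang, Wu, and Yang [WWY26] recently overcame this obstacle for $k=3$. Their partial function has an $O(\log n)$-qubit protocol and requires $\widetilde\Omega(n^{1/32})$ classical bits.

**The obstacle at four players.** Their proof views a transcript as the set of triangles of a tripartite graph and applies the graph regularity tools of [KLM24, AFKLM24]. With four or more players a transcript is described by a hypergraph. Extending these tools to hypergraphs is posed as an open problem by Kelley and Lyu [KL25]. This leaves the following question.

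> *Is there an explicit function with logarithmic quantum and polynomial randomized NOF complexity for every constant number of players?*

We show that there is, and we also improve the three-player exponent.

### 1.1 Our contributions

We use a multi-round variant of Raz's problem, in which each of the two inputs is spread over $k-1$ foreheads.

**Definition 1.1 (Hidden Orthogonal Product (HOP) problem).** Let $k,q\ge3$ and let $m$ be even. Forehead $i$ carries a pair $x_i=(u_i,v_i)$ of elements of a finite field. The product $\prod_{i\ne1}u_i$ is decoded as $m\times m$ orthogonal matrices $A_1,\dots,A_q$, and $\prod_{i\ne2}v_i$ is decoded as $B_1,\dots,B_q$. Put
$$V=(A_1B_1A_2B_2\cdots A_qB_q)_{11}.$$
The players must output $+1$ if $V\ge1/5$ and $-1$ if $V\le-1/5$.

Definition 2.1 gives the encoding. Each forehead holds $n=8k2^kq\,m^{k-1}\lceil\log m\rceil$ bits, and the function is computable in polynomial time on its promise.

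**Theorem 1.2 (Quantum upper bound).** The HOP problem has a bounded-error quantum NOF protocol with $O(q\log m)$ qubits of communication. It uses no prior entanglement, and only two players speak.

**Theorem 1.3 (Randomized lower bound).** There is an absolute constant $m_0$ such that, for all $k\ge3$, all even $m\ge m_0$, and all $3\le q\le\log m$, every bounded-error randomized NOF protocol for the HOP problem costs $\Omega(m^{1/2-1/q})$ bits. The implied constant is absolute.

**Corollary 1.4.** For all large $n$ there are explicit $k$-player partial Boolean functions, with $n$ bits per forehead, having the following complexities.

1. For fixed $k\ge3$ and $\varepsilon>0$: quantum $O(\log n)$ and randomized $\Omega(n^{1/(2k-2)-\varepsilon})$.
2. For $3\le k\le\kappa\log n$, where $\kappa>0$ is an absolute constant: quantum $O(\log^2n)$ and randomized $\Omega\big((n/\log^2n)^{1/(2k-2)}\big)$.

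*Proof.* Take $q=\lceil1/\varepsilon\rceil+2$ in the first case and $q=\lfloor\log m\rfloor$ in the second. Choose the largest even $m$ that fits in $n$ bits, and pad the input. Since $(8k2^k)^{1/(k-1)}\le14$, we have $m=\Omega\big((n/(q\log n))^{1/(k-1)}\big)$. In the second case $m^{-1/q}\ge1/4$. Now apply Theorems 1.2 and 1.3. ∎

The second bound is superpolynomial in $\log n$ whenever $k=o(\log n/\log\log n)$. For $k=3$ it is $\widetilde\Omega(n^{1/4})$.

Two features of [WWY26] are not retained. Their quantum protocol needs only one clean qubit per run, and it also works in the number-in-hand model. Ours starts from a pure state and uses the overlap of the views. We prove nothing new about their particular function.

### 1.2 Related work

To our knowledge, [WWY26] is the only earlier explicit separation of polylogarithmic quantum from polynomial randomized communication in the unrestricted NOF model with $k\ge3$. Gavinsky and Pudlák [GP08] and Yang and Zhang [YZ25, YZ26] obtained separations for relations against non-interactive, simultaneous, or one-way classical protocols. The NOF lifting theorems of [WW26, Wan26] are also for one-way protocols. For two players, exponential separations are now known even for total functions [Gav26, LG26]. Our function is partial, and our method does not settle the question in [KL25] about deterministic versus randomized protocols for $k\ge4$.

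Several of our ingredients are known.

- Box norms with long sides and their Hölder inequality appear in [Hat09, DKK15]. Their two-dimensional versions were brought to NOF complexity in [KLM24].
- For $k=t=2$, our subadditivity lemma is a case of the Bhatia–Kittaneh inequality for partitioned matrices [BK90]. We have not found its use on NOF protocol trees in the literature.
- The mixing bound follows the Fourier approach to interleaved products of Arunachalam, Girish, and Lifshitz [AGL23]. It uses a variant of the Gaussian coupling of Ellis, Kindler, Lifshitz, and Minzer [EKLM24].
- The reduction to product distributions combines Kilian's randomization [Kil88] with the idea of crossing a constant gap in small steps, as in Raz and Tal [RT19].

### 1.3 Technical overview

A *box* is a product of $k$ lists, each consisting of $t$ random forehead values. The box norm $\|w\|$ of a weight $w\ge0$ is the $t^k$-th root of the expected product of $w$ over a box.

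**Step 1. Follow the protocol tree.** A bit written by player $i$ is constant on each line of the box in direction $i$. It therefore makes only $t^{k-1}$ binary choices on $t^k$ points. Hölder's inequality turns this into $\|w\|^t\le\|w_0\|^t+\|w_1\|^t$, where $w_0,w_1$ are the parts of $w$ on the two branches. So after $c$ bits, some leaf retains a $2^{-c/t}$ fraction of the norm.

**Step 2. Lift a rectangle bound.** To bound the correlation of a protocol $\Pi$ with a score $S$, we apply Step 1 to $1+S\Pi$. On a leaf this weight equals $1+S$ or $1-S$. If $S$ is nearly unbiased on two-party rectangles of measure $2^{-O(t)}$, then our gadget makes both norms close to $1$. The correlation is then about $c/t$ at most.

**Step 3. Pass to a product distribution.** Step 2 needs the two decoded inputs to be independent, and then $V$ fluctuates by only about $m^{-1/2}$. We slide the center of these fluctuations from $-1/2$ to $1/2$. A correct protocol must change its answer on the way. Hence at some position it has correlation $\Omega(m^{-1/2})$ with the sign of the fluctuation.

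**Step 4. Compare the bounds.** We show that this sign has very small bias on rectangles for $t=\Theta(m^{1-1/q})$. Thus $c/t=\Omega(m^{-1/2})$, which gives $c=\Omega(m^{1/2-1/q})$.

## 2 Preliminaries

**Notation.** Logarithms are to base 2. Finite sets carry the uniform measure, and the orthogonal group $\mathrm O(m)$ carries Haar measure. A *density* is a nonnegative function of mean $1$, and we identify it with the distribution it defines. An invertible matrix $\Gamma$ has polar decomposition $\Gamma=UP$, where $U\in\mathrm O(m)$ and $P=(\Gamma^{\mathsf T}\Gamma)^{1/2}$. If $\Gamma$ has independent standard Gaussian entries, then $U$ is Haar and independent of $P$, and the law of $P$ is invariant under orthogonal conjugation.

We use one consequence of Hölder's inequality twice:
$$\mathbb E|X|\ge(\mathbb EX^2)^{3/2}/(\mathbb EX^4)^{1/2}.\tag{2.1}$$

**Communication complexity.** A deterministic NOF protocol of cost $c$ is a binary tree of depth at most $c$. Each internal node has a speaker $i$ and a Boolean function that does not depend on $x_i$. Each leaf has an output in $\{\pm1\}$. A randomized protocol is a distribution over such trees. Bounded error means error at most $1/3$ on every promised input. In a quantum protocol the players have the same views and send qubits to one another.

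**Input representations.** Put
$$\lambda=\lceil\log m\rceil,\qquad b=12qm^2\lambda,\qquad \ell=4k2^kq\,m^{k-1}\lambda,\qquad n=2\ell.$$
Let $\mathbb F=\mathbb F_{2^\ell}$ and $\mathcal Y=\{0,1\}^b$. Let $\pi:\mathbb F\to\mathcal Y$ keep the first $b$ coordinates in a fixed basis over $\mathbb F_2$. For $x_i=(u_i,v_i)\in\mathbb F^2$, define
$$y(x)=\pi\Big(\prod_{i\ne1}u_i\Big),\qquad z(x)=\pi\Big(\prod_{i\ne2}v_i\Big).$$
Player 1 knows $y(x)$ and player 2 knows $z(x)$.

Divide $\mathbb R$ into $2^{12\lambda}$ intervals of equal standard Gaussian measure. A block of $12\lambda$ bits names an interval and represents its median. A string of $m^2$ blocks thus represents an $m\times m$ matrix. The string is *valid* if the least singular value of this matrix is at least $m^{-3}$. A valid string *decodes* to the orthogonal polar factor of its matrix. An element of $\mathcal Y$ consists of $q$ such strings.

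**Definition 2.1 (HOP function).** Suppose all $2q$ strings in $y,z\in\mathcal Y$ are valid. Let them decode to $A_1,\dots,A_q$ and $B_1,\dots,B_q$, and put $V=(A_1B_1\cdots A_qB_q)_{11}$. Set $\mathsf f(y,z)=+1$ if $V\ge1/5$ and $\mathsf f(y,z)=-1$ if $V\le-1/5$. In all other cases $\mathsf f(y,z)=*$, meaning that the input is outside the promise. The HOP function is $\mathsf F(x)=\mathsf f(y(x),z(x))$.

Because of the gap and the singular value bound, $\mathsf F$ can be evaluated on its promise by polynomial-time numerical approximation.

## 3 Quantum protocol

We prove Theorem 1.2 with a Hadamard test. Write $W=A_1B_1\cdots A_qB_q$.

**Protocol 1.** Perform 100 copies of steps 1–3 in parallel.

1. Player 2 prepares $\frac1{\sqrt2}(|0\rangle+|1\rangle)\otimes e_1$.
2. Players 2 and 1 alternately apply $B_q,A_q,\dots,B_1,A_1$, controlled on the first qubit. They pass the register between operations.
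3. Player 1 measures the first qubit in the Hadamard basis and records $\pm1$.

Player 1 outputs the sign of the average outcome.

The state before measurement is $\frac1{\sqrt2}(|0\rangle\otimes e_1+|1\rangle\otimes We_1)$. The outcome $+1$ has probability $\frac14\|e_1+We_1\|_2^2=(1+V)/2$. So the average outcome has mean $V$ and variance at most $1/100$. Since $|V|\ge1/5$, Chebyshev's inequality bounds the error by $1/4$. There are $2q-1$ messages of $100(1+\lambda)$ qubits each. ∎

## 4 Randomized lower bound

For a protocol $\Pi$, define its *fiber average*
$$H(y,z)=\mathbb E[\Pi(x)\mid y(x)=y,\ z(x)=z].$$
The expectation is over uniform $x$ and the coins of $\Pi$. If $\Pi$ computes $\mathsf F$ with bounded error, then $H\cdot\mathsf f\ge1/3$ wherever $\mathsf f\ne*$.

Let $\alpha,\beta$ be densities on $\mathcal Y$. We call $S:\mathcal Y^2\to[-\frac12,\frac12]$ *$(t,\epsilon)$-balanced* on $\alpha\times\beta$ if
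$$\big|\mathbb E_{y\sim\alpha,\,z\sim\beta}[f(y)g(z)S(y,z)]\big|\le\epsilon$$
for all $f,g:\mathcal Y\to[0,3^t]$ with $\mathbb E_\alpha f=\mathbb E_\beta g=1$.

The lower bound follows from two statements. The first limits the correlation of a short protocol with any balanced score. It holds for arbitrary $b$ and $\ell$ satisfying its hypothesis.

**Theorem 4.1 (Lifting).** Let $k\ge3$ and $t\ge2$ be integers, let $M\ge1$, and suppose
$$\ell\ge\log k+2^{k-1}\big(b+kt^{k-2}\log(3^tM)+\log(10t)\big).\tag{4.1}$$
Let $\alpha,\beta\le M$ be densities on $\mathcal Y$, and let $S$ be $(t,\epsilon)$-balanced on $\alpha\times\beta$. Then the fiber average of every randomized NOF protocol of cost $c$ satisfies
$$1+\mathbb E_{\alpha\times\beta}[SH]\le2^{(c+1)/t}(1+\epsilon).$$

The second says that a correct protocol does correlate with a balanced score.

**Lemma 4.2 (Correlation on a product distribution).** Let $m,q$ be as in Theorem 1.3, and put $t=\lfloor m^{1-1/q}/400\rfloor$. Suppose $H:\mathcal Y^2\to[-1,1]$ satisfies $H\cdot\mathsf f\ge1/3$ wherever $\mathsf f\ne*$. Then there are densities $\alpha,\beta\le m^{qm}$ and a $\big(t,\frac1{300\sqrt m}\big)$-balanced score $S$ on $\alpha\times\beta$ with
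$$\mathbb E_{\alpha\times\beta}[SH]\ge\frac1{20\sqrt m}.$$

We prove these in Sections 4.1 and 4.2.

*Proof of Theorem 1.3.* Apply Lemma 4.2 to the fiber average of a bounded-error protocol of cost $c$, and put $M=m^{qm}$. Since $t\le m/400$, we have $\log(3^tM)\le2qm\lambda$. The bracket in (4.1) is therefore at most
$$(12+2k+1)\,qm^{k-1}\lambda\le7kqm^{k-1}\lambda.$$
As $\ell=2^{k-1}\cdot8kqm^{k-1}\lambda$, condition (4.1) holds. Theorem 4.1 gives
$$2^{(c+1)/t}\ge\frac{1+1/(20\sqrt m)}{1+1/(300\sqrt m)}\ge1+\frac1{25\sqrt m}.$$
Hence $c\ge t/(25\sqrt m)-1=\Omega(m^{1/2-1/q})$. ∎

### 4.1 Lifting via box norms

Let $\mathcal X=\mathcal X_1\times\dots\times\mathcal X_k$ be a product of finite sets. Sample independent uniform elements $x_{i,j}\in\mathcal X_i$ for $i\in[k]$ and $j\in[t]$. For $\omega\in[t]^k$, write $x^\omega=(x_{1,\omega_1},\dots,x_{k,\omega_k})$. The *box norm* of $w:\mathcal X\to[0,\infty)$ is
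$$\|w\|=\Big(\mathbb E\prod_{\omega\in[t]^k}w(x^\omega)\Big)^{1/t^k}.$$
It is monotone in $w$, and $\|1\|=1$.

#### 4.1.1 Box norms along a protocol tree

We include the proof of the following known inequality [Hat09, DKK15].

**Lemma 4.3 (Hölder inequality for boxes).** For nonnegative functions $(w_\omega)_{\omega\in[t]^k}$,
$$\mathbb E\prod_\omega w_\omega(x^\omega)\le\prod_\omega\|w_\omega\|.$$

*Proof.* Fix a direction $i$ and condition on the samples in all other directions. The conditional expectation factors as $\prod_{j=1}^tT_j$, where
$$T_j=\mathbb E_{x_{i,j}}\prod_{\omega:\,\omega_i=j}w_\omega(x^\omega).$$
Hölder's inequality gives $\mathbb E\prod_jT_j\le\prod_j(\mathbb ET_j^t)^{1/t}$. The quantity $\mathbb ET_j^t$ has the original form, with each $w_\omega$ replaced by the function whose index is $\omega$ with its $i$-th entry set to $j$. Apply this step for $i=1,\dots,k$ in turn. We obtain $t^k$ factors, one for each $\sigma\in[t]^k$. The factor for $\sigma$ uses $w_\sigma$ at every point and has exponent $1/t^k$, so it equals $\|w_\sigma\|$. ∎

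The next lemma is where we use that the protocol is classical.

**Lemma 4.4 (Subadditivity).** Let $w\ge0$. Let $\mathcal C$ range over the sets of inputs reaching the leaves of a deterministic NOF protocol. Then
$$\|w\|^t\le\sum_{\mathcal C}\|w\mathbf 1_{\mathcal C}\|^t.$$

*Proof.* Let $\mathsf a:\mathcal X\to\{0,1\}$ be a function that does not depend on $x_i$. Put $w_1=w\mathsf a$ and $w_0=w(1-\mathsf a)$. Partition $[t]^k$ into its $t^{k-1}$ lines in direction $i$. On each line $L$, the value $\mathsf a(x^\omega)$ is constant. Hence
$$\prod_{\omega\in L}w(x^\omega)=\prod_{\omega\in L}w_0(x^\omega)+\prod_{\omega\in L}w_1(x^\omega).$$
Multiply over all lines and expand. The terms are indexed by maps $\sigma$ from lines to $\{0,1\}$. Applying Lemma 4.3 to each term gives
$$\|w\|^{t^k}\le\sum_\sigma\prod_L\|w_{\sigma(L)}\|^t=\big(\|w_0\|^t+\|w_1\|^t\big)^{t^{k-1}}.$$
Thus $\|w\|^t\le\|w_0\|^t+\|w_1\|^t$. Apply this at every internal node, to $w$ restricted to the inputs reaching that node. ∎

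#### 4.1.2 The gadget on a box

Put $r=k-1$, $\delta=1/(10t)$, and $\Lambda=3^tM$. Both $y(x)$ and $z(x)$ are copies of the gadget
$$G(u_1,\dots,u_r)=\pi(u_1\cdots u_r).$$
We show that its values on an $r$-dimensional box may be replaced by independent uniform strings, at a small multiplicative cost.

**Lemma 4.5 (Gadget estimates).** Assume (4.1).

1. For every $y\in\mathcal Y$, $\Pr[G=y]\ge(1-\delta)2^{-b}$.
2. For $\omega\in[t]^r$, let $\phi_\omega:\mathcal Y\to[0,\infty)$ satisfy $\max\phi_\omega\le\Lambda\,\mathbb E\phi_\omega$. Then, for a random box $(u^\omega)$ in $\mathbb F^r$,
$$\mathbb E\prod_\omega\phi_\omega(G(u^\omega))\le(1+\delta)^{t^r}\prod_\omega\mathbb E\phi_\omega.$$

*Proof.* Let $c_1,\dots,c_r:\mathbb F^r\to[-1,1]$, where $c_i$ does not depend on $u_i$. Let $\chi$ be a nontrivial additive character of $\mathbb F$. Applying Cauchy–Schwarz once in each variable, as in [BNS92], gives
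$$\Big|\mathbb E\,\chi(u_1\cdots u_r)\prod_ic_i\Big|^{2^r}\le\mathbb E_{u,u'}\,\chi\Big(\prod_i(u_i+u_i')\Big)\le r2^{-\ell}.$$
For the last step, average over $u_r$. The result is zero unless $u_i=u_i'$ for some $i<r$.

A density $\phi$ on $\mathcal Y$ has Fourier coefficients of absolute value at most $1$. Each nontrivial character of $\mathcal Y$, composed with $\pi$, is a nontrivial character of $\mathbb F$. Therefore (4.1) yields
$$\Big|\mathbb E\,(\phi(G)-1)\prod_ic_i\Big|\le2^b(r2^{-\ell})^{1/2^r}\le\delta\Lambda^{-rt^{r-1}}.\tag{4.2}$$
Taking $\phi=2^b\mathbf 1_{\{y\}}$ and all $c_i=1$ proves part 1.

For part 2, we may assume that each $\phi_\omega$ is a density bounded by $\Lambda$. For $E\subseteq[t]^r$, put $\Psi(E)=\mathbb E\prod_{\omega\in E}\phi_\omega(G(u^\omega))$. We prove $\Psi(E)\le(1+\delta)^{|E|}$ by induction on $|E|$.

Fix $\omega\in E$. Let $E'$ consist of the indices in $E$ that differ from $\omega$ in every coordinate, and let $E''=E\setminus(E'\cup\{\omega\})$. Then $|E''|\le rt^{r-1}$. Condition on all samples except the $r$ entries of $u^\omega$. The factors indexed by $E'$ become constants. Each factor indexed by $E''$ is bounded by $\Lambda$ and fails to depend on at least one entry of $u^\omega$. So (4.2) gives
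$$\Psi(E)-\Psi(E\setminus\{\omega\})\le\delta\,\Psi(E').$$
By induction, both $\Psi(E\setminus\{\omega\})$ and $\Psi(E')$ are at most $(1+\delta)^{|E|-1}$. ∎

#### 4.1.3 Proof of the lifting theorem

*Proof of Theorem 4.1.* By averaging, it suffices to treat a deterministic protocol $\Pi$. We regard $\alpha,\beta,S$ as functions of $x$ through $y(x)$ and $z(x)$. Define
$$w=(\alpha\beta)^{1/t}(1+S\Pi),\qquad w_\pm=(\alpha\beta)^{1/t}(1\pm S).$$
The exponent $1/t$ makes $\alpha$ count once on each line in direction 1, and $\beta$ once on each line in direction 2.

**Step 1. Bound a two-party grid.** For independent $y_1,\dots,y_t\sim\alpha$ and $z_1,\dots,z_t\sim\beta$, we claim that
$$\mathbb E\prod_{i,j\in[t]}(1\pm S(y_i,z_j))\le(1+\epsilon)^{t^2}.\tag{4.3}$$
Remove the factors one at a time. To remove the factor $(i,j)$, condition on all samples except $y_i$ and $z_j$. The other remaining factors multiply to a positive constant times $f(y_i)g(z_j)$. Each of $f,g$ is a product of fewer than $t$ terms in $[\frac12,\frac32]$. After normalization to mean $1$, both are at most $3^t$. Since $S$ is balanced, the factor $(i,j)$ multiplies the expectation by at most $1+\epsilon$. This proves (4.3).

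**Step 2. Bound $\|w_\pm\|$.** Write $\omega=(j,i,\sigma)$ with $\sigma\in[t]^{k-2}$. Then $y(x^\omega)=y_{i,\sigma}$ does not depend on $j$, and $z(x^\omega)=z_{j,\sigma}$ does not depend on $i$. We have
$$\|w_\pm\|^{t^k}=\mathbb E\prod_\sigma\Big[\prod_i\alpha(y_{i,\sigma})\prod_j\beta(z_{j,\sigma})\prod_{i,j}\big(1\pm S(y_{i,\sigma},z_{j,\sigma})\big)\Big].$$
The arrays $(y_{i,\sigma})$ and $(z_{j,\sigma})$ are independent, because one is computed from the $u$'s and the other from the $v$'s. Each is the array of values of $G$ on an $r$-dimensional box.

Fix the $z$-array. Up to a constant factor, the integrand is a product over $(i,\sigma)$ of the functions
$$y\mapsto\alpha(y)\prod_j(1\pm S(y,z_{j,\sigma})),$$
evaluated at $y_{i,\sigma}$. Each such function has maximum at most $M(3/2)^t$ and mean at least $2^{-t}$. Lemma 4.5(2) therefore replaces the $y$-array by independent uniform strings, at a cost of $(1+\delta)^{t^{k-1}}$.

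Now fix these strings and replace the $z$-array in the same way. The expectation then factors over $\sigma$, and each factor is the left side of (4.3). Since $2t^{k-1}\le t^k$, we obtain
$$\|w_\pm\|\le(1+\delta)(1+\epsilon).$$

**Step 3. Bound $\|w\|$.** The output $\Pi$ is constant on each leaf $\mathcal C$. So $w\mathbf 1_{\mathcal C}$ is at most $w_+$ or at most $w_-$. There are at most $2^c$ leaves, and Lemma 4.4 gives
$$\|w\|\le2^{c/t}(1+\delta)(1+\epsilon).\tag{4.4}$$

**Step 4. Recover the correlation.** Apply Lemma 4.3 with the following functions:

- $w$ at the index $(1,1,\dots,1)$;
- $\alpha^{1/t}$ at the indices $(j,1,1,\dots,1)$ with $j\ge2$;
- $\beta^{1/t}$ at the indices $(1,i,1,\dots,1)$ with $i\ge2$;
- the constant $1$ at all other indices.

Since $\alpha$ does not depend on $x_1$ and $\beta$ does not depend on $x_2$, this gives
$$\mathbb E_x[\alpha\beta(1+S\Pi)]\le\|w\|\,\|\alpha^{1/t}\|^{t-1}\|\beta^{1/t}\|^{t-1}.$$
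Lemma 4.5(2) gives $\|\alpha^{1/t}\|^{t^k}\le(1+\delta)^{t^{k-1}}$, and likewise for $\beta$. So the right side is at most $(1+\delta)^2\|w\|$.

The left side equals
$$\sum_{y,z}\Pr[G=y]\Pr[G=z]\,\alpha(y)\beta(z)\big(1+S(y,z)H(y,z)\big).$$
All terms are nonnegative. By Lemma 4.5(1), the sum is at least $(1-\delta)^2(1+\mathbb E_{\alpha\times\beta}[SH])$. Combining this with (4.4) proves the theorem, because
$$(1+\delta)^3(1-\delta)^{-2}\le e^{6\delta}\le2^{1/t}.$$
∎

### 4.2 Correlation on a product distribution

We now prove Lemma 4.2. Only the two-party function $\mathsf f$ is involved. We need a mixing bound, proved in Appendix A, and an encoder, constructed in Appendix B.

**Theorem 4.6 (Mixing bound).** Let $m\ge3$, $q\ge1$, and $d\ge2$ be integers with
$$\zeta:=\sqrt m\,(22d/m)^q\le1/2.$$
Let $A=(A_1,\dots,A_q)$ and $B=(B_1,\dots,B_q)$ consist of independent Haar matrices in $\mathrm O(m)$, and put $\xi=(A_1B_1\cdots A_qB_q)_{11}$. For all densities $f,g\le e^d$ on $\mathrm O(m)^q$,
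$$\big|\mathbb E[f(A)g(B)\operatorname{sgn}\xi]\big|\le3\zeta.$$

**Claim 4.7 (Encoding).** For $m,q$ as in Theorem 1.3, there is a randomized map $\mathsf{enc}$ from $\mathrm O(m)$ to strings of $12m^2\lambda$ bits with two properties.

1. If $U$ is Haar, then with probability at least $1-\frac1{200q}$ the string $\mathsf{enc}(U)$ is valid and decodes to a matrix within $\frac1{40q}$ of $U$ in operator norm.
2. If $p,p'$ are unit vectors and $U$ is Haar conditioned on $Up=p'$, then $\mathsf{enc}(U)$ has density at most $m^m$.

*Proof of Lemma 4.2.* For $U=(U_1,\dots,U_{2q})\in\mathrm O(m)^{2q}$, encode the matrices independently. Let $y$ collect the strings with odd index and $z$ those with even index. Write $\overline H(U)$ for the expectation of $H(y,z)$ over the encoding.

**Step 1. Average over level sets.** Let $\mathcal K\subset\mathrm O(m)$ be the stabilizer of $e_1$. For $a\in[-1,1]$, fix an orthogonal matrix $W_a$ with $(1,1)$ entry $a$. Define a distribution $\mu_a$ as follows. Sample independent Haar matrices $U_1,\dots,U_{2q-1}\in\mathrm O(m)$ and $K_1,K_2\in\mathcal K$. Then choose $U_{2q}$ so that
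$$U_1\cdots U_{2q}=K_1W_aK_2.$$
The group $\mathcal K$ is transitive on unit vectors with a given first coordinate. So any two choices of $W_a$ lie in the same double coset of $\mathcal K$, and $\mu_a$ depends only on $a$. Put $h(a)=\mathbb E_{\mu_a}\overline H$.

Each $U_i$ is marginally Haar under $\mu_a$. By Claim 4.7(1), with probability at least $0.99$ all strings are valid and the decoded value $V$ is within $1/20$ of $a$. Since $0.99/3-0.01\ge0.3$,
$$h(a)\ge0.3\quad(a\ge1/4),\qquad h(a)\le-0.3\quad(a\le-1/4).\tag{4.5}$$

**Step 2. Embed a shifted random instance.** Let $U_1',\dots,U_{2q}'$ be independent Haar matrices in $\mathrm O(m-1)$. Put $W'=U_1'\cdots U_{2q}'$ and $\xi=W'_{11}$.

For $\theta\in[-\frac12,\frac12]$, choose angles $\varphi,\psi$ with $\cos(\varphi-\psi)=\theta+\frac12$ and $\cos(\varphi+\psi)=\theta-\frac12$. Then $\cos\varphi\cos\psi=\theta$ and $\sin\varphi\sin\psi=\frac12$. The unit vectors
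$$p=(\cos\varphi,\sin\varphi,0,\dots,0),\qquad p'=(\cos\psi,\sin\psi,0,\dots,0)$$
satisfy $\langle p,(1\oplus W')p'\rangle=\theta+\xi/2$.

Let $R=(R_0,\dots,R_{2q})$ consist of independent Haar matrices in $\mathrm O(m)$, conditioned on $R_0e_1=p$ and $R_{2q}e_1=p'$. Put
$$U_i=R_{i-1}^{\mathsf T}(1\oplus U_i')R_i.$$
Fix $U'$. Given $R_0$ and $R_{2q}$, the matrices $U_1,\dots,U_{2q-1}$ are independent and Haar. The full product is $R_0^{\mathsf T}(1\oplus W')R_{2q}$. Its $(1,1)$ entry is $\theta+\xi/2$, and its law is invariant under multiplication by $\mathcal K$ on either side. Hence $U\sim\mu_{\theta+\xi/2}$, and
$$\mathbb E_{R,U'}[\operatorname{sgn}(\xi)\overline H(U)]=\mathbb E[\operatorname{sgn}(\xi)\,h(\theta+\xi/2)].\tag{4.6}$$

**Step 3. Integrate over the shift.** Put $I(s)=\int_{-1/2}^{1/2}h(\theta+s/2)\,d\theta$. For $0\le s\le1$,
$$I(s)-I(-s)=\int_{(1-s)/2}^{(1+s)/2}h-\int_{-(1+s)/2}^{-(1-s)/2}h\ \ge\ 0.6s-3\cdot\mathbf 1[s>1/2],$$
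by (4.5) and $|h|\le1$.

The variable $\xi$ is symmetric, with $\mathbb E\xi^2=1/(m-1)$ and $\mathbb E\xi^4\le3/(m-1)^2$. So (2.1) gives $\mathbb E|\xi|\ge1/\sqrt{3m}$, and Chebyshev's inequality gives $\Pr[|\xi|>1/2]\le4/(m-1)$. For large $m$, the average of (4.6) over $\theta$ is therefore
$$\tfrac12\,\mathbb E\big[I(|\xi|)-I(-|\xi|)\big]\ge\frac{0.3}{\sqrt{3m}}-\frac6{m-1}\ge\frac1{10\sqrt m}.$$
Fix $\theta$ and $R$ for which $\mathbb E_{U'}[\operatorname{sgn}(\xi)\overline H(U)]\ge1/(10\sqrt m)$.

**Step 4. Define the score.** Let $A'$ and $B'$ be the tuples of odd- and even-indexed matrices $U_i'$. With $R$ fixed, $y$ depends only on $A'$ and its encoding randomness. Likewise $z$ depends only on $B'$ and its encoding randomness. So $(y,z)$ has a product distribution $\alpha\times\beta$.

The matrices $U_i$ are now independent, and each is Haar conditioned on mapping $R_i^{\mathsf T}e_1$ to $R_{i-1}^{\mathsf T}e_1$. Claim 4.7(2) gives $\alpha,\beta\le m^{qm}$. Define
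$$S(y,z)=\tfrac12\,\mathbb E[\operatorname{sgn}\xi\mid y,z],$$
with $S=0$ outside the support. Step 3 gives $\mathbb E_{\alpha\times\beta}[SH]\ge1/(20\sqrt m)$.

It remains to check balance. Let $f,g\le3^t$ be densities with respect to $\alpha,\beta$. Then $f'(A')=\mathbb E[f(y)\mid A']$ and $g'(B')=\mathbb E[g(z)\mid B']$ are densities bounded by $e^{2t}$, and
$$\mathbb E[fgS]=\tfrac12\,\mathbb E[f'(A')g'(B')\operatorname{sgn}\xi].$$
Apply Theorem 4.6 in dimension $m-1$ with $d=2t$. We have $44t/(m-1)\le m^{-1/q}/8$ and $q\ge3$, so $\zeta\le1/(512\sqrt m)$. Hence $|\mathbb E[fgS]|\le3\zeta/2\le1/(300\sqrt m)$. ∎

## AI Declaration

This paper, including its proofs, was produced by an AI system. It has not been checked by a human referee or by a proof assistant.

## A The mixing bound

We use the following standard facts about spherical harmonics [Vil68, Chapter IX]. For $m\ge3$, let $\mathcal H_j\subseteq(\mathbb R^m)^{\otimes j}$ be the space of symmetric traceless tensors. Let $\rho_j(U)$ be the restriction of $U^{\otimes j}$ to $\mathcal H_j$.

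- The $\rho_j$ are absolutely irreducible, pairwise inequivalent representations of $\mathrm O(m)$.
- Their dimensions satisfy $\binom{m+j-2}{j}\le D_j\le m^j$.
- In a suitable orthonormal basis, $\rho_j(U)_{11}=Z_j(U_{11})$ for a polynomial $Z_j$ of degree $j$. The functions $\sqrt{D_j}\,Z_j$ form an orthonormal basis of $L^2$ for the law of $U_{11}$ under Haar measure.

We also use Gaussian hypercontractivity [OD14, Chapters 9 and 11]. A polynomial $F$ of degree $D$ in independent standard Gaussians satisfies $\|F\|_p\le(p-1)^{D/2}\|F\|_2$ for $p\ge2$.

*Proof of Theorem 4.6.* Define
$$\widehat f_j=\mathbb E[f(A)\,\rho_j(A_1)\otimes\dots\otimes\rho_j(A_q)],$$
and define $\widehat g_j$ in the same way.

**Step 1. Expand the sign.** We have
$$Z_j(\xi)=\sum_{i_1,\dots,i_{2q-1}}\rho_j(A_1)_{1i_1}\,\rho_j(B_1)_{i_1i_2}\cdots\rho_j(B_q)_{i_{2q-1}1}.$$
Multiply by $f(A)g(B)$ and take expectations. Each term becomes an entry of $\widehat f_j$ times an entry of $\widehat g_j$. Every summation index occurs in both entries, so no entry is used twice. Cauchy–Schwarz gives $|\mathbb E[fgZ_j(\xi)]|\le\|\widehat f_j\|_{\mathrm F}\|\widehat g_j\|_{\mathrm F}$.

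The function $\operatorname{sgn}\xi$ has mean zero, and its coefficients in the orthonormal basis are at most $1$ in absolute value. Since $fg$ is bounded, we may integrate the expansion term by term:
$$\big|\mathbb E[fg\operatorname{sgn}\xi]\big|\le\sum_{j\ge1}\sqrt{D_j}\,\|\widehat f_j\|_{\mathrm F}\|\widehat g_j\|_{\mathrm F}.\tag{A.1}$$

**Step 2. Compare Haar and Gaussian moments.** For any $m\times m$ matrix $\Gamma$, let $\rho_j(\Gamma)$ be the compression of $\Gamma^{\otimes j}$ to $\mathcal H_j$. For a real matrix $X$ of the same size as $\widehat f_j$ with $\|X\|_{\mathrm F}=1$, put
$$F(\Gamma_1,\dots,\Gamma_q)=\langle X,\rho_j(\Gamma_1)\otimes\dots\otimes\rho_j(\Gamma_q)\rangle.$$
This is a polynomial of degree $jq$. We claim that, for Haar $A$ and $p\ge2$,
$$\|F(A)\|_p\le(4pj/m)^{jq/2}.\tag{A.2}$$

Let $\Gamma=UP$ be the polar decomposition of a standard Gaussian matrix. Then $\rho_j(\Gamma)=\rho_j(U)\rho_j(P)$. By conjugation invariance, $\mathbb E\rho_j(P)$ commutes with the representation $\rho_j$. Schur's lemma shows that it is a scalar $\kappa_j$.

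To estimate $\kappa_j$, let $\nu=(e_1+\mathrm ie_2)/\sqrt2$. The unit tensor $\nu^{\otimes j}$ is symmetric and traceless. Evaluating on it and using Jensen's inequality gives
$$\kappa_j=\mathbb E\Big(\frac{P_{11}+P_{22}}2\Big)^j\ge\Big(\frac{\mathbb E\operatorname{Tr}P}m\Big)^j.$$
A uniformly chosen eigenvalue of $P$ has second moment $m$ and fourth moment $m(2m+1)$. So (2.1) gives $\kappa_j\ge(\sqrt m/2)^j$.

Next, Wick's formula gives
$$\mathbb E[\rho_j(\Gamma)_{ab}\,\rho_j(\Gamma)_{a'b'}]=j!\,\mathbf 1[a=a',\,b=b'].$$
Indeed, a pairing that joins two factors of the same copy takes a trace and vanishes. The other $j!$ pairings contribute equally, by symmetry of the tensors.

Take independent standard Gaussian matrices $\Gamma_i=A_iP_i$. The preceding facts give
$$\mathbb E[F(\Gamma)\mid A]=\kappa_j^qF(A),\qquad\|F(\Gamma)\|_2^2=(j!)^q.$$
By Jensen's inequality and hypercontractivity,
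$$\|F(A)\|_p\le\kappa_j^{-q}(p-1)^{jq/2}(j!)^{q/2}.$$
Since $j!\le j^j$, this proves (A.2).

**Step 3. Bound the low degrees.** Let $1\le j\le d$ and $p=2d/j$. As $f\le e^d$ is a density, $\|f\|_{p/(p-1)}\le e^{d/p}=e^{j/2}$. Hölder's inequality and (A.2) give
$$\|\widehat f_j\|_{\mathrm F}=\sup_X\mathbb E[fF]\le e^{j/2}(8d/m)^{jq/2}\le(22d/m)^{jq/2}.$$
The same bound holds for $g$. So the $j$-th term of (A.1) is at most $\zeta^j$, and these terms sum to at most $2\zeta$.

**Step 4. Bound the high degrees.** Schur orthogonality and Bessel's inequality give
$$\sum_jD_j^q\|\widehat f_j\|_{\mathrm F}^2\le\mathbb Ef^2\le e^d,$$
and likewise for $g$. For $j>d$ we have $D_j\ge\binom{m+d-2}{d}\ge(m/d)^d$. By Cauchy–Schwarz, the terms of (A.1) with $j>d$ sum to at most
$$\big(e\,(d/m)^{q-1/2}\big)^d\le\zeta^d\le\zeta.$$
Adding the two bounds gives $3\zeta$. ∎

## B Additional proofs

*Proof of Claim 4.7.* Since $m$ is even, there is an orthogonal skew-symmetric $m\times m$ matrix. Let $J$ be a Haar-random conjugate of it. Put $\sigma=1/(100q)$, choose $\vartheta$ uniformly from $[\sigma,2\sigma]$, and set
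$$N=\cos\vartheta\,I+\sin\vartheta\,J.$$
Then $N$ is orthogonal and $\|N-I\|_{\mathrm{op}}\le2\sigma$. Independently, let $P$ be the positive polar factor of a standard Gaussian matrix. The string $\mathsf{enc}(U)$ lists the intervals containing the entries of $\Gamma=NUP$. Let $\widetilde\Gamma$ be the matrix that this string represents.

**Step 1. Bound the decoding error.** If $U$ is Haar, then $\Gamma$ is standard Gaussian, with orthogonal polar factor $NU$.

An entry lies outside $[-m^2,m^2]$ with probability at most $m^{-4}$. At most $3m^7$ of the intervals meet $[-m^2,m^2]$ and have length greater than $m^{-5}$, and each has probability at most $m^{-12}$. A union bound over the entries shows that $\|\widetilde\Gamma-\Gamma\|_{\mathrm F}\le m^{-4}$, except with probability $2m^{-2}$.

The distance from a column of $\Gamma$ to the span of the others is the absolute value of a standard Gaussian. The least singular value is at least $m^{-1/2}$ times the least such distance. It is therefore at least $m^{-2}$, except with probability $m^{-1/2}$.

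Suppose neither exception occurs. Then the string is valid. Write $\widetilde\Gamma=\widetilde U\widetilde P$ for the polar decomposition, and put $\Delta=\widetilde\Gamma-\Gamma$ and $X=(NU)^{\mathsf T}\widetilde U-I$. As in [Li95], direct expansion gives
$$X\widetilde P+PX=(NU)^{\mathsf T}\Delta-\Delta^{\mathsf T}\widetilde U.$$
Taking the Frobenius inner product with $X$ yields $m^{-2}\|X\|_{\mathrm F}^2\le2\|\Delta\|_{\mathrm F}\|X\|_{\mathrm F}$. Hence $\|\widetilde U-NU\|_{\mathrm F}\le2m^{-2}$, and
$$\|\widetilde U-U\|_{\mathrm{op}}\le2\sigma+2m^{-2}\le\frac1{40q}.$$
The failure probability is at most $2m^{-2}+m^{-1/2}\le1/(200q)$, because $q\le\log m$ and $m$ is large.

**Step 2. Bound the density.** The vector $Jp'$ is uniform on the unit sphere of $p'^{\perp}$. The angle between $p'$ and a uniform unit vector has density $\sin^{m-2}\vartheta\big/\int_0^\pi\sin^{m-2}$. So the density of $Np'$, with respect to the uniform measure on the sphere, is at most
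$$\frac{\pi}{\sigma(\sigma/2)^{m-2}}\le(2/\sigma)^m=(200q)^m\le m^m.$$

Let $U$ be Haar conditioned on $Up=p'$. Given $N$, the matrix $NU$ is Haar conditioned on mapping $p$ to $Np'$. Haar measure itself is the mixture of these conditional measures with a uniform image vector. Thus $NU$ has density at most $m^m$ with respect to Haar measure.

Multiplying by $P$ and recording the intervals is a fixed randomized map that sends Haar measure to the uniform distribution on strings. It therefore preserves this density bound. ∎
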